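\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bB}{\mathbb B}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\sF}{\mathsf F}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline\partial}
\newcommand{\hH}{\widehat H}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\hch}{\widehat{\mathrm{ch}}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\str}{\mathrm{Tr}_s}
\DeclareMathOperator{\curv}{curv}
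\DeclareMathOperator{\bc}{bc}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Deligne cohomology and orbifold RRG]{Deligne valued Riemann-Roch-Grothendieck for arbitrary maps of compact complex orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Riemann-Roch-Grothendieck theorem in rational Deligne cohomology for coherent sheaves and arbitrary holomorphic maps of compact complex orbifolds. It implies the Bott-Chern formula for all such maps, which Ma, Tang, Tseng, and Wei obtained for embeddings. For manifolds it removes the projectivity hypothesis from a theorem of Grivaux and refines the theorem of Bismut, Shen, and Wei.
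\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Riemann-Roch beyond projective manifolds}

For a map $f\colon X\to Y$ of projective manifolds and a coherent sheaf $\cF$ on $X$, Grothendieck's theorem states that
\begin{equation}\label{eq:GRR}
\ch(f_!\cF)\,\Td(TY)=f_*\big(\ch(\cF)\,\Td(TX)\big).
\end{equation}
On general compact complex manifolds, a sheaf need not have a locally free resolution and a map need not factor through a projective bundle. Both the strength of \eqref{eq:GRR} and its difficulty then depend on the cohomology theory in which it is read.

O'Brian, Toledo, and Tong \cite{OTT} proved \eqref{eq:GRR} in Hodge cohomology, and Levy \cite{Levy} proved a topological version. Clausen and Scholze \cite{ClS} treat the Hodge case by condensed methods; see \cite{Clausen} for their approach to Deligne cohomology. Bismut, Shen, and Wei \cite{BSW} proved \eqref{eq:GRR} in Bott-Chern cohomology, using Block's superconnections \cite{Block} and Bismut's hypoelliptic Laplacian \cite{Bi13}.

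Rational Deligne cohomology is finer than Bott-Chern cohomology, because it contains the intermediate Jacobians modulo torsion. For instance, it determines a line bundle up to torsion, whereas Bott-Chern cohomology does not see unitary flat line bundles. Grivaux \cite{Gr10} constructed a Deligne valued Chern character of coherent sheaves and proved \eqref{eq:GRR} for projective morphisms, leaving the general case open. See \cite{Gr13} for a partial result in degree one, and \cite{Wu} for projective morphisms in rational Bott-Chern cohomology.

For orbifolds, the work of Kawasaki \cite{Kawasaki} and, in the algebraic category, of To\"en \cite{Toen} shows that \eqref{eq:GRR} must be written on the inertia orbifold. Extending work of X.~Ma \cite{Ma}, Q.~Ma, Tang, Tseng, and Wei \cite{MTTW} defined
\[
\ch_\BC\colon K(X)\longrightarrow H^{(=)}_\BC(IX,\C)=\bigoplus_pH^{p,p}_\BC(IX,\C)
\]
on the Grothendieck group of coherent sheaves of a compact complex orbifold. Their main theorem is \eqref{eq:GRR} for embeddings. Xu \cite{Xu} proved the Bott-Chern formula for equivariant maps of compact complex manifolds with finite group actions.

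\subsection{Context and purpose}

The formula for general maps of orbifolds is proposed as a goal in \cite{MTTW}. The purpose of this paper is to prove it for compact orbifolds, and to do so in Deligne cohomology.

There are two obstacles. The first is analytic and is present for manifolds. The local index theorem for the Dolbeault operator is available when the Hermitian form satisfies $\dbar\partial\omega=0$ \cite{Bi89}, and such a metric need not exist. This is the reason for the hypoelliptic theory in \cite{Bi13,BSW}. The second is geometric. A complex orbifold need not be a global quotient by a finite group, and the projective covers used for algebraic stacks are not available.

\subsection{Main results}

For a compact complex orbifold $X$, put
\[
H_D(X)=\bigoplus_pH_D^{2p}(X,\Q(p)),\qquad H_D(X)_\C=H_D(X)\otimes_\Q\C .
\]
Scalars are extended only to accommodate the eigenvalues of stabilizers. We construct a ring homomorphism
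\[
\ch_D\colon K(X)\longrightarrow H_D(IX)_\C
\]
which commutes with pullbacks and lifts $\ch_\BC$. The corresponding Todd class $\Td_D$ is given by \eqref{eq:Todd}.

\begin{thm}\label{thm:main}
Let $f\colon X\to Y$ be a holomorphic map of compact complex orbifolds and let $\cF\in D^b_{\mathrm{coh}}(X)$. Then
\begin{equation}\label{eq:main}
\ch_D(Rf_*\cF)\,\Td_D(TY)=If_*\big(\ch_D(\cF)\,\Td_D(TX)\big)\quad\text{in }H_D(IY)_\C .
\end{equation}
\end{thm}

The orbifolds need not be effective or K\"ahler, and $f$ need not be representable or projective.

\begin{coro}\label{coro:BC}
Under the same hypotheses,
\[
\ch_\BC(Rf_*\cF)\,\Td_\BC(TY)=If_*\big(\ch_\BC(\cF)\,\Td_\BC(TX)\big)\quad\text{in }H^{(=)}_\BC(IY,\C).
\]
\end{coro}

\begin{coro}\label{coro:manifolds}
Formula \eqref{eq:GRR} holds in $\bigoplus_pH^{2p}_D(Y,\Q(p))$ for every holomorphic map of compact complex manifolds and every coherent sheaf.
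\end{coro}

Corollary \ref{coro:BC} contains \cite[Theorem 1.1]{MTTW} and the formulas of \cite{BSW,Xu}. Corollary \ref{coro:manifolds} settles the case left open in \cite{Gr10}. To our knowledge both corollaries are new. None of the Riemann-Roch theorems quoted above is used in the proof.

\subsection{Construction and proof strategy}

We describe Deligne classes as differential characters modulo the Hodge filtration. To compute such a class, one may complete $\dbar$ by any operator of negative degree; it need not be the adjoint of $\dbar$. Now by \cite{Bi89}, the Dolbeault operator differs from the spin$^c$ Dirac operator by the Clifford action of a multiple of $\dbar\omega-\partial\omega$. The term $\partial\omega$ acts with degree $-1$, so \emph{we are free to reverse its sign}. The resulting operator is not self-adjoint, but its three-form is a multiple of $d\omega$ and hence closed. A local index theorem therefore holds for every Hermitian metric. This observation is the main new ingredient.

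A K\"unneth argument lifts the local index theorem to differential characters, and the diagonal identifies the class that appears with the Todd class. This proves \eqref{eq:main} for projections $M\times Y\to Y$ with $M$ a manifold. We also prove \eqref{eq:main} for closed suborbifolds, \'etale maps, and projective bundles. A d\'evissage by root orbifolds reduces the theorem to these four cases, so no analysis on orbifold fibers is needed.

\subsection{Outlook and organization}

Compactness and rational coefficients are used throughout. We do not treat proper maps of noncompact orbifolds, or torsion.

Section \ref{sec:orb} reviews orbifolds and contains the d\'evissage. Sections \ref{sec:Deligne} and \ref{sec:chern} construct the pushforward and the Chern character. Section \ref{sec:elementary} treats the three geometric cases, and Section \ref{sec:index} contains the index theory. Section \ref{sec:general} proves the main results, and Section \ref{sec:example} applies them to families of complex tori.

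\section{Orbifolds and coherent sheaves}\label{sec:orb}

In this section we fix conventions and prove the two geometric statements needed for the reduction.

\subsection{Conventions}

An orbifold is a proper \'etale groupoid up to Morita equivalence, and a map is a generalized morphism. Fiber products are those of stacks. Apart from open subsets and total spaces of vector bundles, all orbifolds are compact. They may have components of different dimensions. We write $|X|$ for the underlying space. Integration on a chart $[U/G]$ is $|G|^{-1}\int_U$. By Pardon's theorem \cite{Pardon}, every compact smooth orbifold has the form $[P/K]$, with $P$ a closed manifold and $K$ a compact Lie group.

The inertia orbifold $IX$ is locally $\coprod_{(g)}[U^g/Z_G(g)]$. A map $B\to IX$ is a map $B\to X$ together with an automorphism of that map, so $I$ commutes with fiber products. Let $\beta\colon IX\to X$ be the projection. For a bundle or complex $E$ on $X$, the tautological automorphism gives an eigenspace decomposition $\beta^*E=\bigoplus_\lambda E_\lambda$, indexed by roots of unity.

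A \emph{closed suborbifold} is locally $[U_0/G]\subset[U/G]$, with $U_0$ a closed invariant complex submanifold. A \emph{covering} is a representable proper \'etale map. A \emph{gerbe} is locally $[U/H]\to[U/G]$ for a surjection $H\to G$. Every \'etale map of compact orbifolds is a gerbe followed by a covering: divide by the kernels of the maps on stabilizers. We write $\PP(V)$ for the bundle of lines in $V$.

We use the standard properties of $Rf_*$: Grauert's coherence theorem, the projection formula, and base change in transversal squares. They pass from complex spaces to orbifolds because taking invariants under a finite group is exact. Pullbacks and tensor products are derived unless we say otherwise.

\subsection{Antiholomorphic flat superconnections}

A \emph{flat superconnection} on $X$ is a smooth $\mathbb Z$-graded bundle $E$ of finite rank with an operator
\[
A''=v_0+\nabla''+v_2+\cdots,\qquad (A'')^2=0,
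\]
where $\nabla''$ is a $\dbar$-connection and $v_k\in\Omega^{0,k}(X,\End^{1-k}E)$. Its sheaf $\cE=\cA^{0,\bullet}(E)$ is a dg-module over the Dolbeault algebra $\cA^{0,\bullet}$. On small charts, forgetting the group, $\cE$ is isomorphic to $\cA^{0,\bullet}\otimes_\cO L$ for a bounded complex $L$ of holomorphic vector bundles \cite{Block}, \cite[Chapter 5]{BSW}.

\begin{prop}\label{prop:equiv}
\begin{enumerate}
\item For every bounded dg-module $\mathcal N$ over $\cA^{0,\bullet}$, the map $H^0\Hom_{\cA^{0,\bullet}}(\cE,\mathcal N)\to\Hom_{D(\cO_X)}(\cE,\mathcal N)$ is bijective.
\item The homotopy category of flat superconnections is equivalent to $D^b_{\mathrm{coh}}(X)$, compatibly with cones, pullbacks, and tensor products.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\mathcal N\to\mathcal I$ be an injective resolution over $\cO_X$. The map
\[
\mathcal Hom_{\cA^{0,\bullet}}(\cE,\mathcal N)\to\mathcal Hom_\cO(\cE,\mathcal I)
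\]
is a quasi-isomorphism, because locally both sides compute $\mathcal Hom_\cO(L,\mathcal N)$. Both sides consist of acyclic sheaves, so we may take global sections.

(2) This is \cite[Section 6]{MTTW}, which extends \cite{Block,BSW}. We recall why coherence on charts suffices. By (1) and the use of cones, it is enough to represent a coherent sheaf $\cF$. By Malgrange's flatness theorem, $C^\infty\otimes_\cO\cF$ locally has finite resolutions by vector bundles. Since $X=[P/K]$, every irreducible representation of a stabilizer occurs in a smooth vector bundle on $X$. Using partitions of unity we obtain a finite global resolution $(E,v_0)$. Vector bundles are projective $C^\infty$-modules. Hence $\dbar$ lifts to $\nabla''$, and $(A'')^2=0$ can be solved successively for $v_2,v_3,\dots$.
\end{proof}

\subsection{Elementary maps}

\begin{defi}
A map is \emph{elementary} if it is a composition of \'etale maps, inclusions of closed suborbifolds, and projections of projective bundles $\PP(V)$.
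\end{defi}

In a chart, the graph of a map of orbifolds has several branches, which may meet. The tangent bundle of the target separates them.

\begin{prop}\label{prop:graph}
For every holomorphic map $f\colon X\to Y$, the graph $X\to X\times Y$ is elementary.
\end{prop}

\begin{proof}
Let $V=\Hom(\mathrm{pr}_X^*f^*TY,\mathrm{pr}_Y^*TY)$. The identity of $f^*TY$ lifts the graph to a map $X\to V\subset\PP(V\oplus\cO)$. Let $\tilde f\colon U\to U'$ be a local lift of $f$, where $[U'/G]$ is a linear chart of $Y$. Over $U\times U'$ the lifted graph is
\[
U\times G\longrightarrow V|_{U\times U'},\qquad (x,g)\longmapsto(x,g\tilde f(x),dg).
\]
Each sheet is a closed embedding. The sheets of $g$ and $g'$ coincide if $g^{-1}g'$ acts trivially on $U'$, and are disjoint otherwise. So $X$ is a covering of a closed suborbifold of $\PP(V\oplus\cO)$.
\end{proof}

The next statement replaces the envelopes used in \cite{Toen}. It relies on the root construction, for which see \cite{Cadman}.

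\begin{prop}\label{prop:devissage}
The group $K(X)$ is generated by the images of the maps $g_!\colon K(W)\to K(X)$, where $g\colon W\to X$ is holomorphic and $W$ admits an elementary map to a compact complex manifold.
\end{prop}

\begin{proof}
Let $Z\subset X$ be a reduced closed analytic substack. We first construct such a $W$ with a map $g\colon W\to Z$ which is an isomorphism outside a nowhere dense analytic subset of $Z$.

Canonical resolution of singularities commutes with local isomorphisms \cite{BM}, so we may assume that $Z$ is an orbifold. It is a gerbe over an effective orbifold $Z'$. Let $\Sigma\subset|Z'|$ be the locus of nontrivial stabilizers. By Hironaka's theorem there is a modification $M\to|Z'|$, an isomorphism outside $\Sigma$, such that $M$ is a manifold and the preimage of $\Sigma$ is a simple normal crossing divisor $\bigcup D_j$. Let $s_j$ be the canonical section of $\cO(D_j)$. Let $N$ be a common multiple of the orders of the stabilizers of $Z'$.

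Let $M'\to M$ be the gerbe which parametrizes line bundles $L_j$ with isomorphisms $L_j^N\cong\cO(D_j)$, and put
\[
\mathcal R=\Big\{(w_j)\in\bigoplus L_j \;:\; w_j^N=s_j\text{ for all }j\Big\}.
\]
This is a closed suborbifold of the bundle $\PP(\bigoplus L_j\oplus\cO)$ over $M'$. Thus $\mathcal R\to M$ is elementary. It is an isomorphism outside $\bigcup D_j$, and on a polydisc chart $\Delta$ of $\mathcal R$ it has the form $w\mapsto(w_1^N,\dots,w_k^N,w_{k+1},\dots)$.

We claim that $\mathcal R\to|Z'|$ lifts to $Z'$. We may assume that $\Delta$ maps into $U/G$, where $[U/G]$ is a chart of $Z'$ and $U$ is a ball with a linear action. Let $\Delta^\circ=\{w_1\cdots w_k\ne0\}$. The pullback of $U\to U/G$ to $\Delta^\circ$ is a principal $G$-bundle. Its monodromy consists of $N$-th powers, so it is trivial. This gives a lift $\Delta^\circ\to U$. The lift is bounded, so it extends to $\Delta$, and by continuity the extension still covers $\Delta\to U/G$. On a connected open set, two lifts differ by a unique element of $G$. Hence the local lifts glue to a map $\mathcal R\to Z'$. We take $W=\mathcal R\times_{Z'}Z$, which is a gerbe over $\mathcal R$.

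Now let $\cF$ be a coherent sheaf with reduced support $Z$, and argue by induction on $\dim Z$. After filtering by powers of the ideal of $Z$, we may assume that $\cF$ is an $\cO_Z$-module. Let $\cG$ be its underived pullback to $W$. The kernel and cokernel of $\cF\to g_*\cG$, and the sheaves $R^jg_*\cG$ for $j>0$, have supports of smaller dimension. So the induction hypothesis applies to $[\cF]-g_![\cG]$.
\end{proof}

\section{Deligne cohomology of complex orbifolds}\label{sec:Deligne}

In this section we describe Deligne cohomology and its pushforward by differential characters. For manifolds, the description goes back to \cite{GS}, and the duality that we use to \cite{HLZ}.

\subsection{Differential characters}

Let $X$ be a smooth orbifold and let $\mathbb K$ be $\R$ or $\C$. The sheaves $\cA^j$ of $\mathbb K$-valued orbifold forms are a fine resolution of $\mathbb K$ on $|X|$. Put
\[
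\hH^k(X,\mathbb K)=\mathbb H^k\big(|X|,\ \Q\to\cA^0\to\cdots\to\cA^{k-1}\big).
\]
With the Deligne-Beilinson product these groups form a graded commutative ring. Let $\Omega^k_\Q$ denote the closed forms with rational class. There are exact sequences
\begin{gather}
0\to H^{k-1}(X,\mathbb K/\Q)\to\hH^k(X,\mathbb K)\xrightarrow{\curv}\Omega^k_\Q\to0,\label{eq:seq1}\\
0\to\Omega^{k-1}/\Omega^{k-1}_\Q\xrightarrow{\ a\ }\hH^k(X,\mathbb K)\to H^k(X,\Q)\to0,\label{eq:seq2}
\end{gather}
and we have $\curv a(\eta)=d\eta$ and $a(\eta)h=a(\eta\wedge\curv h)$. Moreover $\hH(X,\C)=\hH(X,\R)\oplus a(i\Omega_\R)$, and for real $\eta$ we have $a(i\eta)=0$ only if $\eta$ is exact.

We need two natural constructions on manifolds \cite{CS,BB}.
\begin{itemize}
\item A complex bundle with connection has a character $\hch(\nabla)\in\hH^{\mathrm{ev}}(X,\C)$ whose curvature is the Chern character form. It is additive and multiplicative, and it is real if $\nabla$ is unitary. A change of connection changes it by $a$ of the Chern-Simons form. Universal polynomial identities between rational characteristic classes hold for these characters.
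\item A fiber bundle with closed oriented fibers has an integration along the fibers. It is compatible with base change and with the maps in \eqref{eq:seq1} and \eqref{eq:seq2}, and it satisfies the projection formula.
\end{itemize}

To extend them to $X=[P/K]$, let $E_N$ be an $N$-connected closed manifold with a free $K$-action. We call the map $\pi\colon S=(P\times E_N)/K\to X$ an \emph{approximation}. Its source is a closed manifold.

\begin{lemma}\label{lemma:approx}
For $k<N$, the map $\pi^*$ identifies $\hH^k(X,\mathbb K)$ with the group of characters on $S$ whose curvature is pulled back from $X$. The same holds over open subsets of $X$.
\end{lemma}

\begin{proof}
The fibers of $S\to|X|$ are quotients of $E_N$ by finite groups. So $\pi^*$ is bijective in degrees at most $N$ on cohomology with coefficients in a $\Q$-vector space. It is injective on forms. Now use \eqref{eq:seq1}.
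\end{proof}

Both constructions therefore extend to orbifolds, the second for representable fiber bundles, and keep their properties. Independence of $S$ and naturality follow by taking fiber products of approximations.

\subsection{Definition}

Let $X$ be complex. Give a $(p,q)$-form the \emph{weight} $q-p$, and let
\[
\sF=\sF(X)=\bigoplus_{p\ge q}\Omega^{p,q}(X)
\]
be the algebra of forms of weight at most $0$. In degrees $2p-1$ and $2p$ it is the $p$-th step $F^p$ of the Hodge filtration.

\begin{defi}
We put $H_D(X)=\{h\in\hH^{\mathrm{ev}}(X,\C):\curv h\in\sF\}\big/a(\sF^{\mathrm{odd}})$.
\end{defi}

This is a commutative ring, and its elements of positive degree are nilpotent. Its part of degree $2p$ is the Deligne group $H_D^{2p}(X,\Q(p))$, with the twist trivialized by $(2\pi i)^p$. Indeed, the characters with curvature in $F^p$ form the group $\mathbb H^{2p}$ of
\[
\Q\to\cA^0\to\cdots\to\cA^{2p-1}\to\cA^{2p}/F^p\to\cA^{2p+1}/F^p\to\cdots.
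\]
This complex maps onto $\Q\to\cA^\bullet/F^p$, which is the Dolbeault resolution of the Deligne complex. The kernel is a complex of fine sheaves that ends with $F^p\cA^{2p-1}$ in degree $2p$.

Put $d^c=i(\dbar-\partial)$.

\begin{lemma}\label{lemma:real}
Every class in $H_D(X)$ of degree $2p$ is represented by a real character. A real character represents zero if and only if it equals $a(d^c\gamma)$ for a real $(p-1,p-1)$-form $\gamma$.
\end{lemma}

\begin{proof}
A real $(2p-1)$-form is $\eta+\bar\eta$ with $\eta\in F^p$. Modulo $F^p$, the form $i(\eta+\bar\eta)$ equals the real form $i(\bar\eta-\eta)$. This proves the first claim.

Suppose that $\zeta\in F^p$ and that $a(\zeta)$ is real. Then $\zeta-\bar\zeta=2i\,d(\gamma'+\gamma+\bar\gamma')$, with $\gamma'\in F^p$ and $\gamma$ real of type $(p-1,p-1)$. Comparing types gives $\zeta=2i(d\gamma'+\partial\gamma)$. Since $2i\partial\gamma=i\,d\gamma-d^c\gamma$, we get $a(\zeta)=-a(d^c\gamma)$. The same identity gives the converse.
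\end{proof}

The curvature of a real representative has type $(p,p)$. By Lemma \ref{lemma:real} it defines a natural ring homomorphism
\[
\bc\colon H_D(X)\to H_\BC^{(=)}(X,\R),
\]
which we extend $\C$-linearly to $H_D(X)_\C$.

\subsection{Pushforward}

We work on one component at a time. If $X$ has complex dimension $m$, every real character of degree $2m+1$ has the form $a(\eta)$, and we put $\int_Xa(\eta)=\int_X\eta\in\R/\Q$. The integral of a character of any other degree is defined to be zero.

\begin{lemma}\label{lemma:duality}
Let $\ell\colon\hH^{2m+1-2p}(X,\R)\to\R/\Q$ be a homomorphism. Suppose that there is a smooth real $2p$-form $\theta$ with $\ell(a(\eta))=\int\theta\wedge\eta$ for all $\eta$. Then there is a unique $h\in\hH^{2p}(X,\R)$ with $\ell(u)=\int_Xhu$ for all $u$, and $\curv h=\theta$.
\end{lemma}

\begin{proof}
Since $\ell\circ a$ vanishes on $\Omega_\Q$, Poincar\'e duality gives $\theta\in\Omega_\Q^{2p}$. Any solution $h$ must have curvature $\theta$. After subtracting a character with this curvature, we may assume $\theta=0$. Then $\ell$ factors through $H^{2m+1-2p}(X,\Q)$, so it is given by a unique element of $H^{2p-1}(X,\R/\Q)$.
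\end{proof}

\begin{prop}\label{prop:push}
A holomorphic map $f\colon X\to Y$ induces $f_*\colon H_D(X)\to H_D(Y)$, of degree $2(\dim Y-\dim X)$, with the following properties.
\begin{enumerate}
\item It is functorial, satisfies the projection formula, and commutes with $\bc$.
\item For a representable submersion, $f_*$ is integration along the fibers. For such maps, and for \'etale maps, $f_*$ commutes with base change.
\item If $i\colon D\to Y$ is a closed suborbifold of codimension one, then $i_*1=c_1(\cO(D))$, the class of the character $\hat c_1$ of a Chern connection.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h$ and $h'$ be real representatives on $X$ and $Y$, of degrees $2p$ and $2p'=2p+2\dim Y-2\dim X$. We call $h'$ a direct image of $h$ if there is a real current $\Theta$ of type $(p'-1,p'-1)$ such that
\begin{equation}\label{eq:push}
\int_Xh\,f^*u=\int_Yh'u+\int_Yd^c\Theta\wedge\curv u\qquad\text{for all }u\in\hH^{\mathrm{odd}}(Y,\R).
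\end{equation}
The inclusion of forms into currents induces isomorphisms on $\partial$- and $\dbar$-cohomology, and hence on Bott-Chern and Aeppli cohomology \cite{Stelzig}. So $f_*\curv h=\theta+dd^c\Theta$ with $\theta$ smooth. Lemma \ref{lemma:duality}, applied to $\ell(u)=\int hf^*u-\int d^c\Theta\wedge\curv u$, produces $h'$.

Suppose that the right side of \eqref{eq:push} vanishes for all $u$. Then $dd^c\Theta=-\curv h'$ is smooth. By the same two isomorphisms, $\Theta=\gamma+\partial v+\dbar\bar v$ with $\gamma$ smooth and real. Thus $d^c\Theta-d^c\gamma$ is exact, and Lemma \ref{lemma:duality} gives $h'=-a(d^c\gamma)$. So the class of a direct image is unique. If $h=a(d^c\gamma)$, we can take $h'=0$ and $\Theta=f_*\gamma$. Hence $f_*[h]=[h']$ is well defined.

(1) For a composition $gf$, use the current $\Theta_g+g_*\Theta_f$. For the projection formula, replace $u$ by $ku$ and $\Theta$ by $\Theta\wedge\curv k$, where $k$ is a real representative on $Y$. Compatibility with $\bc$ holds by construction.

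(2) The integral of $h$ along the fibers satisfies \eqref{eq:push} with $\Theta=0$. For a gerbe whose kernel has order $N$, the map $f^*$ is bijective and $f_*=N^{-1}(f^*)^{-1}$. Both descriptions commute with base change.

(3) Let $m=\dim Y$. Since $H^{2m-1}(D,\Q)=0$, the finite-dimensional space $H^{2m-1}(Y,\Q)$ restricts to zero on a neighborhood of $D$. Use \eqref{eq:seq2} and a cut-off function. We find a smaller neighborhood $V$ such that each $u\in\hH^{2m-1}(Y,\R)$ equals $a(\eta)+u'$ with $u'|_V=0$.

Choose a metric on $\cO(D)$ for which the canonical section $s$ has norm $1$ outside a compact set $C\subset V$. The Poincar\'e-Lelong formula reads $\delta_D=\curv\hat c_1+dd^c\Theta$, with $\Theta$ a multiple of $\log|s|$. This is \eqref{eq:push} for $a(\eta)$. For $u'$, the first and last terms of \eqref{eq:push} vanish. Finally, $\hat c_1$ and $u'$ lift to hypercohomology with supports in the disjoint closed sets $C$ and $Y\setminus V$. So $\hat c_1u'=0$.
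\end{proof}

\begin{rmk}\label{rmk:Gysin}
On manifolds $f_*$ is the usual Gysin map defined by currents. Indeed, represent $h$ by a current $\psi$ and a rational cycle $C$ with $d\psi=\curv h-C$. Then $\int hu=\int\psi\wedge\curv u+u(C)$ by \cite{HLZ}. So \eqref{eq:push} says that $h'$ is represented by $(f_*\psi-d^c\Theta,f_*C)$.
\end{rmk}

\section{Chern character}\label{sec:chern}

In this section we define $\ch_D$. The two lemmas on transgression are needed later in infinite rank, so we prove them in that generality.

\subsection{Transgression}\label{subsec:trans}

Fix a compact Hermitian manifold $M$ and put $\bS=\Lambda^{0,\bullet}T^*M$. Let $B$ be a smooth orbifold, and let $E$ and $G$ be $\mathbb Z/2$-graded Hermitian bundles on $M\times B$ and on $B$. Consider the bundles over $B$
\[
\cH=C^\infty(M,\bS\,\widehat\otimes\,E),\qquad\cW=\cH\oplus G .
\]
The case of finite rank is $E=0$. We say that an operator on $\cW$ has \emph{order zero} if it is the sum of an endomorphism of $\bS\,\widehat\otimes\,E$ and a fiberwise operator with smooth kernel. Let $\delta$ be the fiberwise operator $\dbar$, twisted by some connection on $E$. A superconnection on $\cW$ is \emph{admissible} if it has the form
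\[
\bA=s_+\delta+s_-\delta^*+\nabla+Z,\qquad s_\pm>0 .
\]
Here $\nabla$ is induced by connections on $E$ and $G$, and $Z$ is a form on $B$ with values in operators of order zero, of odd total degree.

Admissible superconnections form a convex set. The component of $\bA^2$ of form degree zero is a generalized Laplacian plus a smoothing operator. So $e^{-\bA^2}$ has a smooth kernel which depends smoothly on parameters \cite[Appendix to Chapter 9]{BGV}. This does not require self-adjointness. Put
\[
\ch(\bA)=\varphi\,\str[e^{-\bA^2}],
\]
where $\varphi$ multiplies $2p$-forms by $(2\pi i)^{-p}$. A path $\bA_s$ has a transgression form $\CS(\bA_0,\bA_1)$, whose differential is $\ch(\bA_1)-\ch(\bA_0)$. Up to a constant in each degree it is $\int\str[\dot\bA_se^{-\bA_s^2}]\,ds$. Modulo exact forms it depends only on the end points. In finite rank we put
\[
\hch(\bA)=\hch(\nabla^{G^+})-\hch(\nabla^{G^-})+a(\CS(\nabla,\bA)).
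\]
This is independent of $\nabla$, natural, additive, and multiplicative.

Following \cite{Bunke}, a \emph{taming} of $\cW$ is an invertible odd self-adjoint operator $T$ such that $T-\delta-\delta^*$ has order zero. It is determined by the metrics and by its component $T^+\colon\cW^+\to\cW^-$. A \emph{ray} for $T$ is an admissible path $\bA_u=uT+\nabla+Z_u$, $u\ge1$, where $Z_u$ has positive form degree and is polynomial in $u^{-1}$.

Along a ray, $\bA_u^2-u^2T^2$ has positive form degree, order at most one, and polynomial growth in $u$. The Volterra series around $e^{-u^2T^2}$ is finite, and $T^2$ has a positive lower bound. Hence the kernel of $e^{-\bA_u^2}$ and all its derivatives are $O(e^{-cu^2})$ for some $c>0$. For admissible $\bA$ we can therefore define, modulo exact forms,
\[
\eta(\bA,T)=\lim_{u\to\infty}\CS(\bA_u,\bA),\qquad d\eta(\bA,T)=\ch(\bA).
\]

\begin{lemma}\label{lemma:eta}
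Modulo exact forms, $\eta(\bA,T)$ depends only on $\bA$ and on the homotopy class of the taming. In finite rank, $\hch(\bA)=a(\eta(\bA,T))$.
\end{lemma}

\begin{proof}
A homotopy of tamings and rays, in which the metrics may vary, is a ray over $B\times[0,1]$. Its Chern form tends to zero, which gives the first claim. For the second, deform $T$ so that $T^2=1$, and choose $\nabla$ with $[\nabla,T]=0$. Then $\hch(\nabla)=0$. The transgression along $uT+\nabla$, $u\geq0$, vanishes because $\str[Te^{-u^2-\nabla^2}]=0$.
\end{proof}

\subsection{Compatible superconnections}

Now let $B$ be complex, and let $E$ and $G$ be $\mathbb Z$-graded. Give $\Omega^{p,q}(B,\cW^r)$ the weight $q-p+r$. An operator has weight $w$ if it raises weights by $w$. Let
\[
A''=v_0+\nabla''+v_2+\cdots
\]
be an antiholomorphic superconnection on $\cW$ of weight $1$, with $(A'')^2=0$. We assume that $v_0-\delta$ and $v_2,v_3,\dots$ have order zero, and that $\nabla''$ is induced from $E$ and $G$ up to a term of order zero.

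\begin{defi}
An admissible $\bA$ is \emph{compatible} with $A''$ if all components of $\bA-A''$ have weight at most $-1$.
\end{defi}

An example is $A''+\nabla'+v_0^*$, where $\nabla'$ is a $\partial$-connection that preserves degrees.

\begin{lemma}\label{lemma:weight}
\begin{enumerate}
\item The Chern form of a compatible superconnection, and the transgression form of a path of compatible superconnections, lie in $\sF(B)$.
\item Let $\cW=\cW_1\oplus\cW_2[1]$ be the cone of a closed morphism $\phi\colon\cW_2\to\cW_1$ of degree zero, with $\cW_2$ of finite rank. Let $\bA$ be a direct sum of compatible superconnections on the two summands. Then $\bA+\phi$ is compatible with the cone, and $\CS(\bA,\bA+\phi)=0$.
\item If $v_0$ is exact on each fiber, then $T=v_0+v_0^*$ is a taming. For compatible $\bA$, the class $\eta(\bA,T)$ has a representative in $\sF(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
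(1) Since $(A'')^2=0$, the operator $\bA^2$ has weight at most $0$. So do $e^{-\bA^2}$ and $\dot\bA e^{-\bA^2}$. The supertrace vanishes on operators of nonzero degree on $\cW$.

(2) The operator $\phi\,e^{-(\bA+s\phi)^2}$ is strictly triangular.

(3) Hodge theory shows that $T$ is invertible. The superconnections $\bB_u=A''+\nabla'+u^2v_0^*$ are compatible, and by (1) we may take $\bA=\bB_1$. If $N$ is the number operator of $\cW$, then
\[
u^N\bB_uu^{-N}=uT+\nabla''+\nabla'+\sum_{k\ge2}u^{1-k}v_k
\]
is a ray. Its transgression integrand is $\str[\dot\bB_ue^{-\bB_u^2}]-u^{-1}d\,\str[Ne^{-\bB_u^2}]$. Both supertraces decay exponentially, and the first lies in $\sF(B)$.
\end{proof}

\subsection{The Deligne valued Chern character}

Let $(E,A'')$ be a flat superconnection on $X$ and let $A$ be compatible with it. By Lemma \ref{lemma:weight}(1), $\hch(A)$ defines a class $\ch^0(E)\in H_D(X)$ that does not depend on $A$. By Lemma \ref{lemma:weight}(2) this class is additive on cones. If $\cE$ is acyclic, then $v_0$ is exact on each fiber, and the class vanishes by Lemmas \ref{lemma:eta} and \ref{lemma:weight}(3). Proposition \ref{prop:equiv} now gives a ring homomorphism $\ch^0\colon K(X)\to H_D(X)$ that commutes with pullbacks.

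\begin{defi}
For $\cF\in D^b_{\mathrm{coh}}(X)$ we put $\ch_D(\cF)=\sum_\lambda\ch^0(\cF_\lambda)\otimes\lambda\in H_D(IX)_\C$.
\end{defi}

This is again a ring homomorphism that commutes with pullbacks. A symmetric series in the Chern roots of a holomorphic bundle is a polynomial in the components of $\ch^0$, so it defines a Deligne class. If $x_{\lambda,j}$ are the Chern roots of $V_\lambda$, we put
\begin{equation}\label{eq:Todd}
\Td_D(V)=\prod_j\frac{x_{1,j}}{1-e^{-x_{1,j}}}\ \prod_{\lambda\ne1}\prod_j\frac1{1-\lambda^{-1}e^{-x_{\lambda,j}}}\in H_D(IX)_\C .
\end{equation}
This class is invertible and multiplicative in exact sequences.

\begin{prop}\label{prop:bc}
The map $\bc$ sends $\ch_D$ and $\Td_D$ to the classes $\ch_\BC$ and $\Td_\BC$ of \cite{MTTW}.
\end{prop}

\begin{proof}
Choose Hermitian metrics on the $E^j$, and let $A'$ be the adjoint of $A''$ as in \cite[Section 7]{MTTW}. It has weight $-1$, so $A=A''+A'$ is compatible. We have $A=\nabla+Z$ with $\nabla$ unitary and $Z$ self-adjoint. The superconnection $\nabla+sZ+ds\,\partial_s$ on $X\times[0,1]$ has self-adjoint curvature, so its Chern form is real. Hence $\hch(A)$ is real, and $\bc\ch^0(E)$ is the class of $\ch(A)$. Applying this to each $E_\lambda$ gives the definition of $\ch_\BC$ in \cite[Section 8]{MTTW}. The two Todd classes are the same polynomial in Chern characters.
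\end{proof}

\section{Riemann-Roch-Grothendieck theorem for elementary maps}\label{sec:elementary}

We say that $f$ \emph{satisfies RRG} if \eqref{eq:main} holds for all $\cF$. This property is stable under composition. Moreover, if $g$ and $fg$ satisfy RRG, then \eqref{eq:main} holds for $f$ on the image of $g_!$.

\begin{thm}\label{thm:elementary}
Elementary maps satisfy RRG.
\end{thm}

The proof occupies the next three subsections.

\subsection{Closed suborbifolds}

We use deformation to the normal cone, as in \cite[Chapter 9]{BSW} and \cite[Section 9]{MTTW}. Let $i\colon X\to Y$ be a closed suborbifold with normal bundle $N$. Let $W$ be the blow-up of $Y\times\PP^1$ along $X\times\infty$. Its fiber over $\infty$ is the union of $P=\PP(N\oplus\cO)$ and the blow-up $\widetilde Y$ of $Y$ along $X$. Let $s\colon X\to P$ be the zero section.

Let $\cG$ be the direct image of $\mathrm{pr}_X^*\cF$ under $X\times\PP^1\to W$. By transversality, $\cG$ restricts to $i_*\cF$ on $Y\times0$, to $s_*\cF$ on $P$, and to $0$ on $\widetilde Y$.

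Let $W'$ be the blow-up of $IY\times\PP^1$ along $IX\times\infty$. Linear charts show that it is a union of components of $IW$. Its fiber over $0$ is $IY$. Its fiber over $\infty$ is the sum of two smooth divisors: the bundle $\rho\colon P'=\PP(N_1\oplus\cO)\to IX$, and a divisor $Y'\subset I\widetilde Y$. Therefore
\[
c_1(\cO(IY\times0))=c_1(\cO(P'))+c_1(\cO(Y'))\quad\text{in }H_D(W').
\]
Multiply by $\ch_D(\cG)$ and push forward to $IY$. Proposition \ref{prop:push} gives
\begin{equation}\label{eq:cone}
\ch_D(i_*\cF)=Ii_*\rho_*\big(\ch_D(s_*\cF)|_{P'}\big).
\end{equation}

Let $Q=(N\oplus\cO)/\cO(-1)$ on $P$. The Koszul complex $\Lambda^\bullet Q^*$ resolves $s_*\cO_X$. On $P'$ we have $Q_1=(N_1\oplus\cO)/\cO(-1)$, and $Q_\lambda=\rho^*N_\lambda$ for $\lambda\ne1$. If $r$ is the rank of $N_1$, then
\[
\ch_D(s_*\cF)|_{P'}=\rho^*\ch_D(\cF)\,c_r(Q_1)\,\Td_D(Q)^{-1}.
\]
The Whitney formula gives $c_r(Q_1)c_1(\cO(-1))=c_{r+1}(N_1\oplus\cO)=0$. So we may replace $\Td_D(Q)$ by $\rho^*\Td_D(N)$. Finally, $\rho_*c_r(Q_1)$ has degree zero and equals $\int_{\PP^r}c_r(Q_1)=1$. Thus \eqref{eq:cone} becomes
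\begin{equation}\label{eq:embedding}
\ch_D(i_*\cF)=Ii_*\big(\ch_D(\cF)\,\Td_D(N)^{-1}\big),
\end{equation}
which is equivalent to \eqref{eq:main}.

\subsection{\'Etale maps}

If $f$ is \'etale, then so is $If$, and $TX=f^*TY$. We must show that $\ch_D(f_*E)=If_*\ch_D(E)$ for a flat superconnection $E$. If $e\colon B\to IY$ is \'etale, then $e_*e^*$ is multiplication by a positive rational number on each component of the image. So it suffices to check the identity after pullback by a jointly surjective family of such maps, with $B$ connected. We compute $e^*If_*$ by base change.

Suppose first that $f$ is a covering. Write $e=(y,g)$, where $g$ is an automorphism of $y\colon B\to Y$. We may assume that $X\times_YB$ is a disjoint union of copies of $B$, with maps $x_j\colon B\to X$. Then $y^*f_*E=\bigoplus x_j^*E$, and $g$ permutes the summands. On a cycle of length $l>1$, the automorphism $g$ is conjugate to $e^{2\pi i/l}g$, so this cycle contributes zero to $e^*\ch_D(f_*E)$. The fixed sheets are exactly the sheets of $IX\times_{IY}B$, and they contribute $e^*If_*\ch_D(E)$.

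Suppose next that $f$ is a gerbe. Then $If$ is surjective. Take for $B$ a connected covering of a component of $IX$ on which the kernel of the map on stabilizers becomes a constant group $N$. Write $B\to IX$ as $(x,h)$. The finite group $\Gamma$ generated by $h$ and $N$ acts on $x^*E$. So $x^*E=\bigoplus_\chi V_\chi\otimes E_\chi$, where $V_\chi$ runs over the irreducible representations of $\Gamma$. Since $(fx)^*f_*E=(x^*E)^N$, we get
\[
e^*\ch_D(f_*E)=\sum_\chi\ch^0(E_\chi)\otimes\frac1{|N|}\sum_{n\in N}\chi(hn)=\frac1{|N|}\sum_{n\in N}(x,hn)^*\ch_D(E).
\]
On the other hand, $IX\times_{IY}B=[(B\times hN)/N]$, where $N$ acts on $hN$ by conjugation. So the last expression is $e^*If_*\ch_D(E)$.

\subsection{Projective bundles}

For a submersion $p$ with relative tangent bundle $T_p$, put
\[
\epsilon_p(\cF)=\ch_D(p_!\cF)-Ip_*\big(\ch_D(\cF)\Td_D(T_p)\big).
\]
Let $p\colon P=\PP(V)\to Y$, with $V$ of rank $r$, and let $Q=p^*V/\cO(-1)$. Let $q_1,q_2$ be the projections of $P\times_YP$, and let $\Delta$ be the diagonal, which is a closed suborbifold. Since $q_1\Delta$ is the identity, \eqref{eq:embedding} gives $\epsilon_{q_1}(\Delta_*\cF)=0$. Beilinson's Koszul resolution of the diagonal gives
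\[
[\Delta_*\cF]=\sum_{j=0}^{r-1}(-1)^j\big[q_1^*\cO(-j)\otimes q_2^*(\Lambda^jQ^*\otimes\cF)\big].
\]
By base change and the projection formula,
\begin{equation}\label{eq:relation}
\sum_{j=0}^{r-1}\ch_D(\cO(-j))\,Ip^*\epsilon_j=0,\qquad\epsilon_j=(-1)^j\epsilon_p(\Lambda^jQ^*\otimes\cF).
\end{equation}

Over a component of $IY$ we have $IP=\coprod_\lambda\PP(V_\lambda)$. On $\PP(V_\lambda)$ we have $\ch_D(\cO(-j))=\lambda^je^{-j\xi}$, where $\xi=c_1(\cO(1))$. Let $r_\lambda$ be the rank of $V_\lambda$. For $0\le k<r_\lambda$, multiply \eqref{eq:relation} by $\xi^{r_\lambda-1-k}$ and push forward from $\PP(V_\lambda)$. This gives $r$ linear equations for the $\epsilon_j$. Modulo classes of positive degree, their matrix is $\big(\lambda^j(-j)^k/k!\big)$. This is a confluent Vandermonde matrix, and it is invertible. Classes of positive degree are nilpotent, so all $\epsilon_j$ vanish. In particular $\epsilon_p(\cF)=\epsilon_0=0$. This completes the proof of Theorem \ref{thm:elementary}.\qed

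\section{An index theorem for Hermitian manifolds}\label{sec:index}

In this section $M$ is a compact connected Hermitian manifold of complex dimension $n$, with fundamental form $\omega$. No condition is imposed on $\omega$.

\subsection{A non-self-adjoint Dolbeault operator}

A covector $\xi$ acts on $\bS$ by $c(\xi)=\sqrt2\,(\xi^{0,1}\wedge-\iota_{(\xi^{1,0})^\sharp})$. Antisymmetrization extends $c$ to a linear isomorphism $\Lambda T^*_\C M\to\End\bS$. It sends $(p,q)$-forms to operators of degree $q-p$, so it preserves weights. Let $(e_i)$ be a local orthonormal frame and write $\iota_i=\iota_{e_i}$.

Let $D$ be the spin$^c$ Dirac operator of the Levi-Civita connection and the Chern connection on $\det TM$. Let $\rho$ be half the curvature of the latter; it has type $(1,1)$. We use two formulas of Bismut \cite{Bi89}; see also \cite[Theorems 1.3.7 and 1.4.5]{MM}. First, there is a universal imaginary constant $\kappa$ such that
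\begin{equation}\label{eq:Bismut1}
\sqrt2\,(\dbar+\dbar^*)=D+\kappa\,c(\dbar\omega-\partial\omega).
\end{equation}
Second, let $H$ be a three-form, and twist $D$ by a bundle with a connection of curvature $R^E$. Put $D_H=D+c(H)$. Let $\Delta^H$ be the connection Laplacian of $\nabla^H_U=\nabla_U+c(\iota_UH)$. Then
\begin{equation}\label{eq:Bismut2}
D_H^2=\Delta^H+c(R^E+\rho)+c(dH)+\text{a scalar function}.
\end{equation}
This identity is polynomial in $H$ and in the connection, so it also holds when they are complex.

From now on we take
\[
H=\kappa\,d\omega .
\]
Then $dH=0$, and \eqref{eq:Bismut1} gives, without twisting,
\begin{equation}\label{eq:key}
D_H=\sqrt2\,\dbar+\big(\sqrt2\,\dbar^*+2\kappa\,c(\partial\omega)\big).
\end{equation}
The operator in parentheses has degree $-1$.

Let $B$ be a smooth orbifold. Let $A=\nabla+Z$ be a superconnection on a graded bundle $E$ over $M\times B$, and split the connection as $\nabla=\nabla^M+\nabla^B$. On forms of degree $k$ along $M$, let $c_\eps$ be $\eps^kc$ applied to the factor along $M$. Twist $D_H$ by $\nabla^M$, and let $N$ be the number operator of $\bS$. We define admissible superconnections on $\cH$ by
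\begin{equation}\label{eq:AB}
\bA_\eps=\eps D_H+\nabla^B+c_\eps(Z),\qquad\bB_\eps=(\sqrt2\,\eps)^{-N}\bA_\eps(\sqrt2\,\eps)^N .
\end{equation}
They have the same Chern form.

\begin{lemma}\label{lemma:compatible}
Let $B$ be complex, and let $A$ be compatible with a flat superconnection $A''$ on $M\times B$. Then $\bB_\eps$ is compatible with $A''$, viewed as a superconnection on $\cH$.
\end{lemma}

\begin{proof}
The conjugation in \eqref{eq:AB} turns $\sqrt2\,\eps\dbar$ into $\dbar$. For a $(0,k)$-form $\alpha$ on $M$, it turns $c_\eps(\alpha)$ into exterior multiplication by $\alpha$. By \eqref{eq:key}, the component of $\bB_\eps$ of weight $1$ is therefore $A''$. The other components have weight at most $-1$, because $c$ preserves weights.
\end{proof}

\subsection{The local index theorem}

The next proof is Getzler's rescaling \cite[Chapter 4]{BGV}. It was applied to real closed three-forms in \cite{Bi89}, and to coefficients in a superconnection in \cite{Kahle,BSW}. We give the argument because our operator is not self-adjoint.

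\begin{thm}\label{thm:local}
There is a closed even form $\tau\in\sF(M)$, depending only on $\omega$, such that for all $B$, $E$, and $A$,
\begin{equation}\label{eq:local}
\lim_{\eps\to0}\ch(\bA_\eps)=\int_M\tau\wedge\ch(A).
\end{equation}
Moreover, $\ch(\bB_\eps)$ and $\str[\dot\bB_\eps e^{-\bB_\eps^2}]$ have asymptotic Laurent expansions at $\eps=0$ in the $C^\infty$ topology.
\end{thm}

\begin{proof}
\textbf{Step I. The curvature.} Suppose that $Z$ has degree $k$ along $M$. From $[c(e^i),c(Z)]=-2c(\iota_iZ)$ we get, modulo endomorphisms of Clifford degree at most $k-1$,
\[
[D,c(Z)]\equiv c(\nabla^MZ)-2\sum_ic(\iota_iZ)\nabla_{e_i},\qquad[c(H),c(Z)]\equiv-2\sum_ic(\iota_iZ)c(\iota_iH).
\]
The sum is $c(\nabla^MZ)-2\sum c(\iota_iZ)\nabla^H_{e_i}$. For general $Z$ we also have $c_\eps(Z)^2=c_\eps(Z^2+O(\eps^2))$. Together with \eqref{eq:Bismut2} and $dH=0$, this gives
\begin{equation}\label{eq:square}
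\bA_\eps^2=\eps^2\Big(\Delta^H-2\sum_ic_\eps(\iota_iZ)\nabla^H_{e_i}\Big)+c_\eps\big(A^2+\rho+\eps^2Q_\eps\big).
\end{equation}
Here $Q_\eps$ is an $\End E$-valued form which is polynomial in $\eps$. A nonzero $dH$ would have contributed the singular term $c_\eps(\eps^{-2}dH)$.

\textbf{Step II. The expansion.} Fix $(x,b)\in M\times B$ and take normal coordinates $z$ at $x$. Trivialize $\bS\,\widehat\otimes\,E$ by radial parallel transport for $\nabla^H$. By \eqref{eq:square}, $\bA_\eps^2=\eps^2\Delta_\eps+V_\eps$, where the generalized Laplacian $\Delta_\eps$ and the endomorphism $V_\eps$ are polynomial in $\eps$. After the dilation $z\mapsto\eps z$, this operator has a Taylor series
\[
P_\eps=-\sum_i\partial_i^2+V_0(x)+\sum_{j\ge1}\eps^jP_j ,
\]
where the $P_j$ have polynomial coefficients. Duhamel's formula gives a unique formal solution $k=\sum_{j\geq0}\eps^jk_j(t,z)$ of $(\partial_t+P_\eps)k=0$ with initial value $\delta_0$ and Gaussian decay in $z$.

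Truncating this series at high order and cutting it off gives a parametrix whose error is $O(\eps^J)$, with $J$ as large as we wish. By G\aa rding's inequality, the parabolic estimates for $e^{-t\bA_\eps^2}$, $0<t\le1$, are uniform in $\eps$ for the Sobolev norms defined by $\eps\nabla$. Duhamel's formula therefore gives
\[
\eps^{2n}e^{-\bA_\eps^2}(\exp_x\eps z,x)\sim\sum_{j\geq0}\eps^jk_j(1,z),
\]
with all derivatives, uniformly in $(x,b)$ and for bounded $z$. The operator $\dot\bB_\eps$ is a differential operator and a Laurent polynomial in $\eps$. The last assertion of the theorem follows.

\textbf{Step III. The rescaling.} Write the curvature of $\nabla^H$ on $\bS$ at $x$, evaluated on $(e_j,e_i)$, as $c(\Omega_{ji})$ plus a scalar, where $\Omega_{ji}\in\Lambda^2T^*_{\C,x}M$. Commutators with $c(\Lambda^2)$ preserve exterior degree, so parallel transport for $\nabla^H$ preserves the grading of $\End\bS\cong\Lambda T^*_\C M$. In our trivialization,
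\[
\nabla^H_{\partial_i}=\partial_i+c(\theta_i(z))+a_i(z),\qquad\theta_i(z)=\tfrac12\sum_jz_j\Omega_{ji}+O(|z|^2),
\]
where $\theta_i$ is a two-form and $a_i=O(|z|)$ acts only on $E$.

Under $c_\eps^{-1}$, left multiplication by $c_\eps(e^i)$ becomes $e^i\wedge-\eps^2\iota_i$. By \eqref{eq:square}, the operator $L_\eps=c_\eps^{-1}P_\eps c_\eps$ is therefore a power series in $\eps$ with constant term
\[
L_0=-\sum_i\Big(\partial_i+\tfrac12\sum_jz_j\Omega_{ji}\Big)^2+(A^2+\rho)(x,b).
\]
The Laurent series $c_\eps^{-1}k$ solves the heat equation for $L_\eps$ with initial value $\delta_0$. The operator $L_0$ is triangular for the exterior degree, and its diagonal is $-\sum\partial_i^2$ plus a constant matrix. So tempered solutions of its heat equation are determined by their initial values. Looking at the lowest power of $\eps$, we see that $c_\eps^{-1}k$ has no negative powers, and that its constant term is the heat kernel of $L_0$. By Mehler's formula, the value of this kernel at $t=1$, $z=0$ is
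\[
(4\pi)^{-n}\det{}^{1/2}\Big(\frac{\Omega}{\sinh\Omega}\Big)e^{-\rho}e^{-A^2}.
\]
The supertrace of $c_\eps(\alpha)$ on $\bS$ is $(-2i)^n\eps^{2n}$ times the top coefficient of $\alpha$. This proves \eqref{eq:local} with
\[
\tau=\varphi\Big(\det{}^{1/2}\Big(\frac{\Omega}{\sinh\Omega}\Big)e^{-\rho}\Big).
\]

\textbf{Step IV. Properties of $\tau$.} Take $E$ trivial. By \eqref{eq:key} and $\dbar^2=0$, the operator $D_H^2$ does not raise the degree on $\Omega^{0,\bullet}(M)$. For a function $g$ we have $[D_H^2,g]=\Delta g-2\nabla^H_{\operatorname{grad}g}$. Hence the operators $\nabla^H_U$ do not raise the degree, and neither does their curvature. So $\Omega_{ji}$ has weight at most $0$, and $\tau\in\sF(M)$.

Finally, take $B=S^1$ and $A=d+g\alpha$, where $g$ is a nonconstant function on $S^1$ and $\alpha$ is an odd form on $M$. The left side of \eqref{eq:local} is closed, so the function $\int_M\tau\wedge\varphi e^{-g\,d\alpha}$ is constant. It is a polynomial in $g$, and its linear coefficient gives $\int_M\tau\wedge\varphi\,d\alpha=0$. As $\alpha$ is arbitrary, $\tau$ is closed.
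\end{proof}

\subsection{The index as a differential character}

Now let the base be a closed manifold $S$. The usual construction of the index bundle gives a bundle $G$ of finite rank such that $\cH\oplus G$ has a taming $T$. Choose a superconnection $A_G$ on $G$. For admissible $\bA$ on $\cH$, put
\begin{equation}\label{eq:hch}
\hch(\bA)=a\big(\eta(\bA\oplus A_G,T)\big)-\hch(A_G).
\end{equation}
The curvature of this character is $\ch(\bA)$.

\begin{lemma}\label{lemma:independent}
The character \eqref{eq:hch} does not depend on $G$, $A_G$, or $T$.
\end{lemma}

\begin{proof}
A change of $A_G$ changes both terms by the same transgression. By Lemma \ref{lemma:eta}, we may deform $T$, and we may add to $(G,T)$ any tamed bundle of finite rank.

Let $(G',T')$ be a second choice. Both $G$ and $G'$ represent minus the index in $K^0(S)$. After stabilization we may therefore assume $G=G'$. Then $T'^+-T^+$ has order zero, so it is compact from the Sobolev space $H^1$ to $L^2$. Approximate it by operators of finite rank and use a partition of unity on $S$. After a small deformation of $T'$ we get $T'^+=T^++\alpha\gamma$, where $\gamma\colon\cW^+\to V$ and $\alpha\colon V\to\cW^-$ have smooth kernels and $V$ is a trivial bundle of finite rank. Row and column operations give homotopies of tamings
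\[
\begin{pmatrix}T^++\alpha\gamma&0\\0&1\end{pmatrix}\sim\begin{pmatrix}T^+&-\alpha\\\gamma&1\end{pmatrix}\sim\begin{pmatrix}T^+&0\\0&1+\gamma(T^+)^{-1}\alpha\end{pmatrix}.
\]
So $T$ and $T'$ become homotopic after adding tamed bundles of finite rank.
\end{proof}

By Theorem \ref{thm:local}, the transgression form $\CS(\bB_1,\bB_\eps)$ along the path $\bB$ has an asymptotic expansion in powers of $\eps$ and in $\log\eps$. Let $\zeta(A)$ be its constant term; this form is also defined over an orbifold base. Put
\[
\Ind(A)=\hch(\bB_1)+a(\zeta(A)).
\]
By \eqref{eq:local}, $\curv\Ind(A)=\int_M\tau\wedge\ch(A)$. By Lemma \ref{lemma:independent}, $\Ind$ is natural in $S$, is additive, and changes sign when the grading of $E$ is reversed. If $(V,\nabla^V)$ is a bundle on $S$, we can tensor all the data, including the taming, with $V$. This multiplies $\eta$ and $\zeta$ by $\ch(\nabla^V)$. Therefore
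\begin{equation}\label{eq:linear}
\Ind(A\otimes1+1\otimes\nabla^V)=\Ind(A)\,\hch(\nabla^V).
\end{equation}

The following statement is a variant, for our operator, of the differential index theorems of \cite{BS,FL}. Since the fiber is fixed, it has a formal proof.

\begin{thm}\label{thm:index}
There is a character $\hat\tau\in\hH^{\mathrm{ev}}(M,\C)$ with curvature $\tau$ such that, for all $S$, $E$, and $A$,
\[
\Ind(A)=\int_M\hat\tau\,\hch(A).
\]
\end{thm}

\begin{proof}
Taking $S$ to be a point shows that $\int_M\tau\,\ch(E)$ is rational for every bundle $E$ on $M$. Chern characters span $H^{\mathrm{ev}}(M,\Q)$, so $\tau$ has rational class. Choose any $\hat\tau$ with curvature $\tau$. The difference of the two sides then has zero curvature, so it is a class
\[
e(E,A)\in H^{\mathrm{odd}}(S,\C/\Q).
\]
Two superconnections on $E$ are restrictions of a single one over $S\times S^1$. By naturality and homotopy invariance, $e$ does not depend on $A$. So $e$ is a natural homomorphism
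\[
e\colon K^0(M\times S)\otimes\Q=H^{\mathrm{ev}}(M\times S,\Q)\longrightarrow H^{\mathrm{odd}}(S,\C/\Q).
\]
By \eqref{eq:linear} it is linear over $H^{\mathrm{ev}}(S,\Q)$.

Let $\theta$ generate $H^1(S^1,\Q)$. The map $x\mapsto e(x\theta)$ is a homomorphism $H^{\mathrm{odd}}(M,\Q)\to\C/\Q$. By Poincar\'e duality we can make it vanish by adding to $\hat\tau$ an element of $H^{\mathrm{odd}}(M,\C/\Q)$.

We claim that now $e(xy)=0$ for all $S$ and all $x\in H^\bullet(M,\Q)$, $y\in H^\bullet(S,\Q)$ of equal parity. If both are even, then $e(xy)=e(x)y$, and $e(x)=0$ because it is pulled back from a point. If both are odd, we compute over $S\times S^1\times S^1$:
\[
e(xy)\,\theta_1\theta_2=e(xy\theta_1\theta_2)=-e(x\theta_1)\,y\theta_2=0 .
\]
So $e(xy)=0$. The K\"unneth formula gives $e=0$.
\end{proof}

\section{Riemann-Roch-Grothendieck theorem for arbitrary maps}\label{sec:general}

We now combine Sections \ref{sec:elementary} and \ref{sec:index}.

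\subsection{Projections}

Let $M$ be a compact complex manifold, which we may assume connected. Let $Y$ be a compact complex orbifold and let $p\colon M\times Y\to Y$ be the projection. Let $(E,A'')$ represent $\cF\in D^b_{\mathrm{coh}}(M\times Y)$, and let $(G,A_G'')$ represent $Rp_*\cF$. For manifolds, a comparison like the next one is used in \cite{BSW}.

\begin{lemma}\label{lemma:model}
There is a closed morphism $\phi\colon G\to\cH$ of degree zero whose cone is exact on each fiber over $Y$.
\end{lemma}

\begin{proof}
The sheaves $\cE^j$ are fine, so $p_*\cE=\cA^{0,\bullet}(\cH)$ represents $Rp_*\cF$. Proposition \ref{prop:equiv}(1) gives an $\cA^{0,\bullet}$-linear quasi-isomorphism $\phi\colon\cG\to p_*\cE$.

Let $y$ be a point of a chart, and let $\mathcal K$ be the holomorphic Koszul complex of coordinates centered at $y$. Consider the restriction maps
\[
\mathcal K\otimes\cG\to G_y,\qquad p^*\mathcal K\otimes\cE\to\cA^{0,\bullet}_{M\times y}(E).
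\]
They are quasi-isomorphisms, by the local structure of flat superconnections and the Dolbeault lemma. The second is a map of complexes of fine sheaves, so it induces a quasi-isomorphism $\mathcal K\otimes p_*\cE\to\cH_y$. Since $\mathcal K$ is bounded and free, $1\otimes\phi$ is a quasi-isomorphism. Hence so is $\phi_y\colon G_y\to\cH_y$.
\end{proof}

\begin{thm}\label{thm:projection}
The projection $p\colon M\times Y\to Y$ satisfies RRG.
\end{thm}

\begin{proof}
Choose compatible superconnections $A$ on $E$ and $A_G$ on $G$. By Lemmas \ref{lemma:compatible} and \ref{lemma:weight}(1), we have $\zeta(A)\in\sF(Y)$. By Lemma \ref{lemma:model} and Lemma \ref{lemma:weight}(2),(3), the cone $\cH\oplus G[1]$ has a taming $T$ such that $\eta(\bB_1\oplus A_{G[1]},T)$ has a representative $\eta\in\sF(Y)$.

Let $\pi\colon S\to Y$ be an approximation. We may use $\pi^*T$ in \eqref{eq:hch}. Theorem \ref{thm:index} then gives
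\[
\pi^*\big(\hch(A_G)+a(\eta+\zeta(A))\big)=\Ind(\pi^*A)=\pi^*\int_M\hat\tau\,\hch(A).
\]
By Lemma \ref{lemma:approx} we can remove $\pi^*$. Since $\tau\in\sF(M)$, the character $\hat\tau$ defines a class $\tau_D\in H_D(M)$. We have shown that
\begin{equation}\label{eq:untwisted}
\ch^0(Rp_*\cF)=p_*\big(\tau_D\,\ch^0(\cF)\big)\quad\text{in }H_D(Y)
\end{equation}
for all $Y$ and $\cF$, with $\tau_D$ independent of both.

We identify $\tau_D$ by means of the diagonal, a device familiar from proofs of Riemann-Roch by Hochschild homology \cite{Markarian}. Take $Y=M$ and $\cF=\Delta_*\cO_M$. By \eqref{eq:embedding} and \eqref{eq:untwisted},
\[
1=p_*\big(\tau_D\,\Delta_*(\Td_D(TM)^{-1})\big)=\tau_D\,\Td_D(TM)^{-1}.
\]
So $\tau_D=\Td_D(TM)$.

Finally, $I(M\times Y)=M\times IY$. Base change along $\beta\colon IY\to Y$ commutes with the tautological automorphism, so $(Rp_*\cF)_\lambda=R(Ip)_*(\cF_\lambda)$. Apply \eqref{eq:untwisted} over $IY$ to each $\cF_\lambda$, multiply by $\lambda$, and sum. This gives \eqref{eq:main} for $p$.
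\end{proof}

\subsection{General case}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $W$ has an elementary map to a compact complex manifold $M$. Any holomorphic map from $W$ to a compact orbifold $Y'$ factors as
\[
W\longrightarrow W\times Y'\longrightarrow M\times Y'\longrightarrow Y'.
\]
The first map is elementary by Proposition \ref{prop:graph}. The second is the product of an elementary map with $Y'$, so it is elementary. By Theorems \ref{thm:elementary} and \ref{thm:projection}, every holomorphic map with source $W$ satisfies RRG.

Now let $f\colon X\to Y$ be arbitrary. For $g\colon W\to X$ with $W$ as above, both $g$ and $fg$ satisfy RRG. So \eqref{eq:main} holds for $f$ on the image of $g_!$. These images generate $K(X)$ by Proposition \ref{prop:devissage}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{coro:BC} and \ref{coro:manifolds}]
For the first, apply $\bc$ to \eqref{eq:main} and use Propositions \ref{prop:push}(1) and \ref{prop:bc}. For the second, note that $IY=Y$ and that $H_D(Y)\to H_D(Y)_\C$ is injective.
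\end{proof}

\begin{rmk}
Grivaux \cite{Gr10} shows that a Deligne valued Chern character on compact complex manifolds is determined by its values on line bundles, provided that it is additive, commutes with pullbacks, and satisfies Riemann-Roch for embeddings. By \eqref{eq:embedding} and Remark \ref{rmk:Gysin}, $\ch_D$ is his Chern character when $X$ is a manifold.
\end{rmk}

\section{An example}\label{sec:example}

We close with maps that need not be projective, and with conclusions that are finer than their Bott-Chern versions. Let $f\colon X\to Y$ be a submersion of compact connected complex manifolds whose fibers are complex tori of dimension $g\ge1$. No polarization is assumed. The relative tangent bundle is $f^*V$ for a bundle $V$ on $Y$. For a line bundle $L$ on $X$, Corollary \ref{coro:manifolds} gives
\begin{equation}\label{eq:tori}
\ch_D(Rf_*L)=\Td_D(V)\,f_*e^{c_1(L)} .
\end{equation}

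Take $L=\cO_X$. The right side vanishes because $f_*1=0$. The left side is $\sum_j(-1)^j\ch_D(\Lambda^jR^1f_*\cO_X)$, which is a unit times the top Chern class of $R^1f_*\cO_X$. Hence
\[
c_g(R^1f_*\cO_X)=0\quad\text{in }H_D^{2g}(Y,\Q(g)).
\]

Next suppose that $f$ has a section, which we take as origin. Let $L$ be trivial along this section, and symmetric and nondegenerate of index $k$ on the fibers. Then $U=R^kf_*L$ is a vector bundle of some rank $d$, and the other direct images vanish. The bundle $[2]^*L\otimes L^{-4}$ is trivial on the fibers and along the section, so it is trivial. Since $[2]$ is a covering of degree $4^g$,
\[
4^{g+1}f_*\big(c_1(L)^{g+1}\big)=f_*[2]^*\big(c_1(L)^{g+1}\big)=4^gf_*\big(c_1(L)^{g+1}\big).
\]
So $f_*(c_1(L)^{g+1})=0$, and \eqref{eq:tori} gives $2c_1(U)=d\,c_1(V)$ in $H_D^2(Y,\Q(1))=\operatorname{Pic}(Y)\otimes\Q$. In other words,
\[
(\det U)^{2}\otimes(\det V)^{-d}\quad\text{is a torsion line bundle.}
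\]
The Bott-Chern formula shows only that this bundle is unitary flat. For abelian schemes, the two statements correspond to van der Geer's vanishing of the top Chern class \cite{vdG} and, when $k=0$, to Moret-Bailly's key formula \cite{MB}.

\end{document}
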